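\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\def\<{{\langle}}
\def\>{{\rangle}}

\begin{document}

\title{Conformal variations and isometric\\ immersions of hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An isometric immersion of hyperbolic space amounts to a conformal
variation of a flat submanifold that expands at a constant rate, moves
normally with unit speed and exists for all time. We construct such
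variations in low codimension. The main result is that $\Hy^n$ admits a
smooth isometric immersion into $\R^{2n}$. This is one dimension above
Cartan's local lower bound, whereas earlier constructions need about $4n$
dimensions. The immersion has bounded image and bounded second
fundamental form, and it descends to a nontrivial quotient. For each of
these properties $2n$ is the least possible dimension. We also obtain a
proper isometric embedding of $\Hy^n$ into $\R^{2n+5}$.
\end{abstract}

The problem considered here is to find how many dimensions a Euclidean
space must have in order to contain the complete hyperbolic space $\Hy^n$
as an isometrically immersed submanifold. Throughout, $n\geq 2$, the
curvature of $\Hy^n$ is $-1$ and all maps are of class $C^\infty$.

Hilbert \cite{Hi} proved in 1901 that $\Hy^2$ cannot be isometrically
immersed in $\R^3$. By means of what is now the theory of flat bilinear
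forms, Cartan \cite{Ca} showed that no open subset of $\Hy^n$ can be
isometrically immersed in $\R^{2n-2}$, while there are many local
immersions into $\R^{2n-1}$. It has long been conjectured that none of
the latter is complete. For $n\geq 3$ this is known only under additional
assumptions; see \cite{Mo}, \cite{Xa}, \cite{Ni} and \cite{DOV}, and
\cite{DT} for background.

The known constructions are far from Cartan's bound. In 1955
Blanu\v{s}a \cite{Bl} embedded $\Hy^2$ in $\R^6$ and immersed $\Hy^n$ in
$\R^{6n-5}$. Using his method, Rozendorn \cite{Ro} immersed $\Hy^2$ in
$\R^5$, Henke \cite{He} immersed $\Hy^n$ in $\R^{4n-3}$, and Henke and
Nettekoven \cite{HN} embedded it as a graph in $\R^{6n-6}$. According to
the recent preprint \cite{OA}, every closed Riemannian surface, and hence
$\Hy^2$, can be isometrically immersed in $\R^4$. Since $\Hy^n$ lies
isometrically in a product of $n-1$ planes of curvature $1-n$, this lowers
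Henke's dimension to $4n-4$. We know of no better result for $n\geq 3$.
\vspace{1ex}

Our point of view is that of the conformal variations studied by Dajczer
and Jimenez in \cite{DJ}. In horospherical coordinates, $\Hy^n$ is
$\R\times\R^{n-1}$ with the metric
$$
dt^2+e^{2t}\|dx\|^2.
$$
Thus $f\colon\Hy^n\to\R^N$ is isometric precisely when $f(t,\cdot)$ is a
conformal variation of a flat submanifold, with induced metrics
$e^{2t}\|dx\|^2$, whose variational vector field
$\mathcal T=\partial f/\partial t$ is normal and of unit length. In the
terminology of \cite{DJ}, at each time $\mathcal T$ is a \emph{conformal
infinitesimal bending} with conformal factor one, that is,
$$
\<\mathcal T_*X,f_*Y\>+\<f_*X,\mathcal T_*Y\>=2\<f_*X,f_*Y\>
$$
for all $X,Y$ tangent to the horospheres.

Two observations made in \cite{DJ} indicate how to proceed. The position
vector of a submanifold of a sphere is such a bending, and adding an
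isometric infinitesimal bending does not change the conformal factor. The
first, applied to a product of circles, leads to the generalized
pseudosphere, which ends when the radial speed reaches one. The second
leaves room to wind the circles more and more tightly as their lengths
grow. The difficulty is to do this with very few extra dimensions.

\begin{theorem}\label{main}
For any $n\geq 2$ there is an isometric immersion
$f\colon\Hy^n\to\R^{2n}$. It can be chosen with all of the following
properties:
\begin{itemize}
\item[(i)] The image of $f$ lies in a prescribed open ball.
\item[(ii)] The second fundamental form of $f$ is bounded.
\item[(iii)] $f\circ\phi=f$ for a nontrivial translation $\phi$ of
$\Hy^n$ along a geodesic.
\end{itemize}
\end{theorem}

Hence the least dimension of a Euclidean space in which $\Hy^n$ can be
isometrically immersed is either $2n-1$ or $2n$. We do not decide between
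the two for $n\geq 3$, since this is the conjecture mentioned above.
However, each of the three properties is known to be impossible in
$\R^{2n-1}$, so that in these cases the answer is complete.

\begin{corollary}\label{sharp}
For any $n\geq 2$, each of the following exists if and only if
$N\geq 2n$:
\begin{itemize}
\item[(i)] An isometric immersion $\Hy^n\to\R^N$ with bounded image.
\item[(ii)] An isometric immersion $\Hy^n\to\R^N$ with bounded second
fundamental form.
\item[(iii)] An isometric immersion into $\R^N$ of some complete
hyperbolic $n$-manifold that is not simply connected.
\end{itemize}
\end{corollary}

Our second result says that proper embeddings cost only a bounded number
of further dimensions. It improves on \cite{HN} for all $n\geq 3$, and
its proof is explicit.

\begin{theorem}\label{embedding}
For any $n\geq 2$ there is a proper isometric embedding of $\Hy^n$ into
$\R^{2n+5}$.
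\end{theorem}

The existence of the immersion in Theorem \ref{main} does not depend on
the rate of expansion, which may even vary with the direction. We write
$\Sf^1=\R/2\pi\Z$.

\begin{theorem}\label{warped}
Let $\rho_1,\ldots,\rho_{n-1}$ be positive smooth functions on an open
interval $I$. Then $I\times(\Sf^1)^{n-1}$ with the metric
\begin{equation}\label{metric}
g=dt^2+\rho_1(t)^2dx_1^2+\cdots+\rho_{n-1}(t)^2dx_{n-1}^2
\end{equation}
admits an isometric immersion into any open ball of $\R^{2n}$.
\end{theorem}

Blanu\v{s}a's device, on which we build, is to pass a variable back and
forth between two planes, raising its frequency each time. In \cite{He}
every variable has two planes of its own. Here the variables take turns
in using a single spare plane, and this already gives $\R^{2n+1}$. The
main step is to remove the remaining coordinate, which accounts for the
length of the $t$-lines. These lines are coiled rapidly inside the four
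dimensions occupied by the variable whose turn it is. In this way an
overdetermined system is reduced to a problem for a surface in $\R^4$
with prescribed ends, which is solved by the Nash--Moser theorem.

The coiling is a variant of Nash's twist \cite{Na1} and of the loops used
in convex integration \cite{Gr}. The algebraic elimination in the
linearized equations goes back to \cite{Na2}. Isometric immersions of
surfaces into $\R^4$ were constructed by Poznyak \cite{Po}, by Gromov
\cite{Gr} and in \cite{OA}; none of these results is used below. There is
also a topological obstruction to the coiling. The way we avoid it was
suggested by Feldman's theorem \cite{Fe} that in $\R^3$ a circle can be
deformed into a triply covered circle through curves of nonvanishing
curvature.

\section{A variation of closed curves}

We begin with an isometric variation that takes a circle to a smaller,
multiply covered one. The essential feature is a frame of the planes
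orthogonal to the osculating planes that is constant at both ends.
\vspace{1ex}

We regard $\Co^2$ as $\R^4$ with its real inner product. Variables written
as subscripts denote partial derivatives.

\begin{lemma}\label{curves}
There are smooth maps $\Gamma,\xi_1,\xi_2\colon\R\times\Sf^1\to\Co^2$ of
the variables $(\tau,\theta)$ such that:
\begin{itemize}
\item[(i)] Locally in $\tau$ we have
$\Gamma=(\alpha_1(\tau)e^{ik_1\theta},\alpha_2(\tau)e^{ik_2\theta})$, where
$k_1,k_2$ are nonzero integers and $\alpha_1,\alpha_2$ are smooth real
functions with $k_1^2\alpha_1^2+k_2^2\alpha_2^2=1$.
\item[(ii)] $\Gamma_{\theta\theta}\neq 0$ everywhere, and $\xi_1,\xi_2$ is
an orthonormal basis of $\{\Gamma_\theta,\Gamma_{\theta\theta}\}^\perp$.
\item[(iii)] $\Gamma=(e^{i\theta},0)$ for $\tau\leq 1/3$ and
$\Gamma=(e^{9i\theta}/9,0)$ for $\tau\geq 2/3$. In both cases
$\xi_1=(0,1)$ and $\xi_2=(0,i)$.
\end{itemize}
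\end{lemma}

\begin{proof}
For $k\in\{1,-3\}$ and $\psi\in[0,\pi/2]$ consider the closed curve
$$
C(\theta)=\big(|k|^{-1}\cos\psi\,e^{ik\theta},\
\tfrac12\sin\psi\,e^{2i\theta}\big).
$$
If $\kappa=\pm1$ is the sign of $k$, then
$$
C_\theta=(\kappa i\cos\psi\,e^{ik\theta},\ i\sin\psi\,e^{2i\theta}),\qquad
C_{\theta\theta}=-(|k|\cos\psi\,e^{ik\theta},\ 2\sin\psi\,e^{2i\theta}).
$$
An orthonormal basis of $\{C_\theta,C_{\theta\theta}\}^\perp$ is
$$
N_1=\frac{(-2\sin\psi\,e^{ik\theta},\ |k|\cos\psi\,e^{2i\theta})}
{\sqrt{4\sin^2\psi+k^2\cos^2\psi}},\qquad
N_2=(-\kappa i\sin\psi\,e^{ik\theta},\ i\cos\psi\,e^{2i\theta}).
$$
We replace it by
$$
\xi_1=\cos2\theta\,N_1-\sin2\theta\,N_2,\qquad
\xi_2=\kappa(\sin2\theta\,N_1+\cos2\theta\,N_2).
$$
For $\psi=0$ we obtain
$$
C=(e^{ik\theta}/|k|,0),\qquad\xi_1=(0,1),\qquad\xi_2=(0,\kappa i),
$$
whereas for $\psi=\pi/2$ we obtain
$$
C=(0,e^{2i\theta}/2),\qquad\xi_1=(-e^{i(k-2\kappa)\theta},0),\qquad
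\xi_2=(-ie^{i(k-2\kappa)\theta},0).
$$
Since $k-2\kappa=-1$ for both values of $k$, the last triple does not
depend on $k$.

Let $\psi$ go from $0$ to $\pi/2$ with $k=1$, and then back to $0$ with
$k=-3$. This gives a path of triples $(C,\xi_1,\xi_2)$ from
$$
\big((e^{i\theta},0),(0,1),(0,i)\big)\quad\text{to}\quad
\big((e^{-3i\theta}/3,0),(0,1),(0,-i)\big).
$$
The triples
$\big(\overline{C(3\theta)}/3,\overline{\xi_1(3\theta)},
\overline{\xi_2(3\theta)}\big)$, where the bar is complex conjugation in
both factors, form a second path. It starts where the first one ends,
and it ends at $\big((e^{9i\theta}/9,0),(0,1),(0,i)\big)$. We run through
the four stages for $\tau\in[1/3,2/3]$, taking for $\psi$ a smooth
function of $\tau$ that is constant near the ends of each stage.
\end{proof}

It follows from part $(i)$ that
\begin{equation}\label{normal}
\|\Gamma\|\leq 1,\qquad\|\Gamma_\theta\|=1,\qquad
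\<\Gamma,\Gamma_\theta\>=\<\Gamma_\tau,\Gamma_\theta\>=0,
\end{equation}
and that $\|\Gamma\|$, $\<\Gamma,\Gamma_\tau\>$ and $\|\Gamma_\tau\|$ depend
only on $\tau$. We set $C_0=\max\|\Gamma_\tau\|$.

\section{Slow variations of flat submanifolds}

This section provides normal variations of flat submanifolds of
$\R^{2n}$ that expand at the prescribed rates but have small speed.
Theorem \ref{embedding} is a direct consequence.
\vspace{1ex}

Put $m=n-1$ and consider the metric \eqref{metric} on $I\times\R^m$. We
call a smooth map $G=(G_0,\ldots,G_m)\colon I\times\R^m\to\Co^{m+1}$
\emph{admissible} if $I$ is divided into consecutive compact intervals
$I_j$, $j\in\Z$, on each of which
\begin{equation}\label{admissible}
(G_p,G_0)=\frac{\rho_p(t)}{k_p}\,\Gamma(\tau(t),k_px_p),\qquad
G_l=\frac{\rho_l(t)}{k_l}\,e^{ik_lx_l}\quad\text{for }l\neq 0,p.
\end{equation}
Here the \emph{active index} $p\in\{1,\ldots,m\}$, the \emph{frequencies}
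$k_1,\ldots,k_m>0$ and the affine bijection $\tau\colon I_j\to[0,1]$ all
depend on $j$.

On the two outer thirds of $I_j$ we have $G_0=0$, and $G_p$ has the same
form as the other components. Its frequency is $k_p$ at the end where
$\tau=0$ and $9k_p$ at the other end. Thus the formulas for consecutive
intervals fit together smoothly whenever the frequencies at the common
endpoint agree.

By \eqref{normal}, an admissible map induces the quadratic form
\begin{equation}\label{induced}
\lambda^2dt^2+\sum_{l=1}^m\rho_l^2dx_l^2,
\end{equation}
where $\lambda^2=\|\partial G/\partial t\|^2$ is a smooth function of $t$
alone.

\begin{proposition}\label{slow}
Let $0<\delta\leq 1/2$.
\begin{itemize}
\item[(i)] There is an admissible map with integer frequencies such that
$\|G\|+\lambda\leq\delta$.
\item[(ii)] If $I=\R$ and $\rho_l=e^t$ for all $l$, there is an admissible
map such that $\|G\|+\lambda\leq\delta$ and
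$$
G(t+\log 9,x/9)=G(t,x).
$$
Moreover, $I_{j+m}=I_j+\log 9$ has the same active index as $I_j$, and its
frequencies are nine times those of $I_j$.
\end{itemize}
\end{proposition}

\begin{proof}
By a \emph{round} we mean an interval divided into $m$ equal parts, on
which the indices $1,\ldots,m$ are active in turn. If all frequencies
equal $K$ at the beginning of a round, then all equal $9K$ at its end. Let
$\ell$ be the length of the round and let $B$ be an upper bound on it for
$\sum_l(\rho_l+|\rho_l'|)$. Then \eqref{admissible} gives
\begin{equation}\label{round}
\|G\|+\lambda\leq\frac{B}{K}\Big(1+\frac{mC_0}{\ell}\Big).
\end{equation}

For part $(ii)$ we take the rounds $[q\log9,(q+1)\log9]$, $q\in\Z$, with
initial frequencies $9^qK$. We may use $B=2m\,9^{q+1}$, so the right-hand
side of \eqref{round} is independent of $q$. It is at most $\delta$ if $K$
is large.

For part $(i)$ fix $t_0\in I$, and divide the part of $I$ to the right of
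$t_0$ into consecutive compact intervals $A_1,A_2,\ldots$ Let $\ell_\nu$ be
the length of $A_\nu$ and let $B_\nu$ be the maximum of
$\sum_l(\rho_l+|\rho'_l|)$ on it. Divide $A_\nu$ into $n_\nu$ rounds so that
the $q$-th has length at least $2^{-q}\ell_\nu$. If $K_\nu$ is the frequency
at the beginning of $A_\nu$, then on the $q$-th round
$$
\|G\|+\lambda\leq\frac{B_\nu}{9^{q-1}K_\nu}
\Big(1+\frac{2^qmC_0}{\ell_\nu}\Big)
\leq\frac{B_\nu}{K_\nu}\Big(1+\frac{2mC_0}{\ell_\nu}\Big).
$$
The last expression does not involve $n_\nu$, while
$K_{\nu+1}=9^{n_\nu}K_\nu$. Hence it is at most $\delta$ for every $\nu$ if
we choose first the integer $K_1$ and then $n_1,n_2,\ldots$ large enough. To
the left of $t_0$ we do the same in the direction of decreasing $t$,
starting from the same $K_1$, taken large enough for both sides.
\end{proof}

Given $G$ as in Proposition \ref{slow}, we introduce the parameter
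\begin{equation}\label{s}
s(t)=\int_{t_0}^t\sqrt{1-\lambda^2}\,dt,
\end{equation}
where $t_0\in I$ is fixed. By \eqref{induced}, the map
\begin{equation}\label{explicit}
\hat f=(s,G)\colon I\times\R^m\to\R\times\Co^{m+1}
\end{equation}
induces the metric $g$. In particular, we have an explicit isometric
immersion of $\Hy^n$ into $\R^{2n+1}$.

\begin{proof}[Proof of Theorem \ref{embedding}]
We apply part $(i)$ of Proposition \ref{slow} to
$\Hy^{n+2}=\R\times\R^{n+1}$. Then \eqref{explicit} is an isometric
immersion $\hat f\colon\Hy^{n+2}\to\R^{2n+5}$. Since $s'\geq 1/2$, the
function $s$ is a diffeomorphism of $\R$.

Suppose that $\hat f(t,x)=\hat f(t',x')$. Then $t=t'$. At that time, for
each $l$ some component of $G$ is a nonzero multiple of $e^{ikx_l}$, with
$k$ a nonzero integer. For the active index this follows from part $(i)$
of Lemma \ref{curves}. Therefore $x-x'\in2\pi\mathbb Q^{n+1}$.

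Let $P\subset\R^{n+1}$ be the orthogonal complement of a vector whose
entries are linearly independent over $\mathbb Q$, and set
$$
\Sigma=\{(t,x)\in\Hy^{n+2}:x\in P,\ \|x\|^2+e^{-2t}=1\}.
$$
In the upper half-space model, with height $e^{-t}$, this is an
$n$-dimensional hemisphere orthogonal to the boundary. Hence $\Sigma$ is
isometric to $\Hy^n$. Since $P$ contains no nonzero rational vector,
$\hat f|_\Sigma$ is injective. It is also proper, because $t$ is a proper
function on $\Sigma$. Thus it is a proper isometric embedding.
\end{proof}

\section{Removing one dimension}

The purpose of this section is to dispense with the coordinate $s$ in
\eqref{explicit}. On each interval $I_j$ only the pair $(G_p,G_0)$ will be
modified, so the question concerns surfaces in $\R^4$.
\vspace{1ex}

Let $J=[s_0,s_1]$, let $J'\subset(s_0,s_1)$ be a compact interval and let
$\gamma\colon J\times\Sf^1\to\R^4$ be a smooth map of the variables
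$(s,\theta)$, not necessarily an immersion. We assume:
\begin{itemize}
\item[(a)] $\<\gamma_s,\gamma_\theta\>=0$, and both $\|\gamma_s\|$ and
$r=\|\gamma_\theta\|>0$ depend only on $s$.
\item[(b)] $\gamma_{\theta\theta}\neq0$ everywhere, and the plane bundle
$\mathcal B=\{\gamma_\theta,\gamma_{\theta\theta}\}^\perp$ has a smooth
orthonormal frame $\xi_1,\xi_2$.
\item[(c)] For $s\notin J'$ the vectors $\xi_1,\xi_2$ are constant and
orthogonal to $\gamma_s$.
\end{itemize}
Notice that $\gamma_{\theta\theta}$ is orthogonal to $\gamma_\theta$ by (a),
so that $\mathcal B$ does have rank two.

\begin{proposition}\label{coil}
Let $\delta>0$. For every sufficiently small $\e>0$ there are smooth maps
$F\colon J\times\Sf^1\to\R^4$ and $\zeta\colon J\to\R$, with $\zeta(s_0)=0$
and $\zeta'=0$ outside $J'$, such that:
\begin{itemize}
\item[(i)] $F$ induces the metric $(1+\|\gamma_s\|^2)ds^2+r^2d\theta^2$.
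\item[(ii)] The difference $F(s,\theta)-\gamma(s,\theta-\zeta(s))$ has
length less than $\delta$. For $s\notin J'$ it equals
$\e\cos(s/\e)\xi_1+\e\sin(s/\e)\xi_2$.
\end{itemize}
\end{proposition}

For the proof we treat $\sigma=s/\e$ as an independent variable, and we
scale the equations so that they remain regular at $\e=0$. Let
$\Omega=J\times\Sf^1\times\Sf^1$ have coordinates $(s,\sigma,\theta)$. The
unknowns are a map $U\colon\Omega\to\R^4$ with $\<U,\gamma_\theta\>=0$, a
function $\eta\colon\Omega\to\R$ and a function $\mu=\mu(s,\sigma)$. For
$\e\in\R$ we set
$$
D=\partial_\sigma+\e\,\partial_s,\qquad W=U+\e\,\eta\,r^{-2}\gamma_\theta,
$$
$$
X=\gamma_s+DW,\qquad Y=\gamma_\theta+\e W_\theta.
$$
The system to be solved is $\Phi=(\Phi_1,\Phi_2,\Phi_3)=0$, where
\begin{equation}\label{S}
\left\{
\begin{aligned}
\Phi_1&=\tfrac12\big(\|X\|^2-1-\|\gamma_s\|^2-\e^2r^{-2}\mu^2\big),\\
\Phi_2&=D\eta-\<W,\gamma_{s\theta}\>+\<X,W_\theta\>-\mu,\\
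\Phi_3&=\<\gamma_\theta,W_\theta\>+\tfrac{\e}{2}\|W_\theta\|^2.
\end{aligned}
\right.\tag{$S$}
\end{equation}
Since $\<W,\gamma_\theta\>=\e\eta$ and $D\gamma_\theta=\e\gamma_{s\theta}$,
we have
\begin{equation}\label{identities}
\e\Phi_2=\<X,Y\>-\e\mu,\qquad 2\e\Phi_3=\|Y\|^2-r^2,\qquad DY=\e X_\theta.
\end{equation}

\begin{lemma}\label{limit}
For $\e=0$ the system $\Phi=0$ has a smooth solution $(U^0,\eta^0,\mu^0)$
for which $X$, $Y$, $DX$ and $Y_\theta$ are linearly independent at every
point. For $s\notin J'$ it is given by
\begin{equation}\label{ends}
U^0=\cos\sigma\,\xi_1+\sin\sigma\,\xi_2,\qquad\eta^0=\mu^0=0,
\end{equation}
and there it satisfies $\Phi=0$ for every $\e$.
\end{lemma}

\begin{proof}
Identify $\mathcal B$ with $\Co$ by means of $\xi_1,\xi_2$. Let
$\beta(s,\theta)\in\Co$ be the $\mathcal B$-component of $\gamma_s$, and
put
$$
R=\sqrt{1+|\beta|^2},\qquad
\omega=\frac{ie^{i\sigma}+\beta/R}{1+ie^{i\sigma}\bar\beta/R}.
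$$
Thus $\omega$ is the value at $ie^{i\sigma}$ of an automorphism of the unit
disc that sends $0$ to $\beta/R$. Hence $|\omega|=1$ and
$\omega_\sigma\neq0$. Denoting by $[\,\cdot\,]$ the mean with respect to
$\sigma$, we also have $[\omega]=\beta/R$. Therefore, there is a unique
smooth map $V\colon\Omega\to\R^4$ with values in $\mathcal B$ such that
$$
V_\sigma=R\omega-\beta,\qquad[V]=0.
$$
Moreover, $[\|V_\sigma\|^2]=R^2-|\beta|^2=1$.

Let $M(s,\theta)=[\<V_\sigma,V_\theta\>]$, and let $\mu^0(s)$ be the mean of
$M$ with respect to $\theta$. Then
$\varphi=\int_0^\theta(\mu^0-M)\,d\theta$ is periodic in $\theta$. We define
$$
U^0(s,\sigma,\theta)=V(s,\sigma+\varphi(s,\theta),\theta),
$$
so that
\begin{equation}\label{means}
[U^0]=0,\qquad[\<U^0_\sigma,U^0_\theta\>]=M+\varphi_\theta=\mu^0.
\end{equation}

Take $\e=0$. Then $X=\gamma_s+U^0_\sigma$ is obtained from $\gamma_s$ by
replacing its $\mathcal B$-component $\beta$ by $R\omega$, with $\omega$
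evaluated at $\sigma+\varphi$. This gives $\Phi_1=0$. Since $U^0$ takes
values in $\mathcal B$, also $\Phi_3=-\<\gamma_{\theta\theta},U^0\>=0$. The
remaining equation reads
$$
\eta_\sigma=\mu^0+\<U^0,\gamma_{s\theta}\>
-\<\gamma_s+U^0_\sigma,U^0_\theta\>.
$$
Its right-hand side has mean zero by \eqref{means}, and we let $\eta^0$ be
the solution with $[\eta^0]=0$.

The vectors $Y=\gamma_\theta$ and $Y_\theta=\gamma_{\theta\theta}$ span
$\mathcal B^\perp$. The $\mathcal B$-components of $X$ and $DX=X_\sigma$ are
$R\omega$ and $R\omega_\sigma$, which are nonzero and orthogonal. This proves
the linear independence.

Finally, let $s\notin J'$. By (c) we have $\beta=0$, and hence
$V=\cos\sigma\,\xi_1+\sin\sigma\,\xi_2$ depends only on $\sigma$. It is
orthogonal to $\gamma_s$, and thus to $\gamma_{s\theta}$. This gives
$M=\mu^0=\varphi=\eta^0=0$, which is \eqref{ends}. For any $\e$ we then have
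$W=V$, $W_\theta=0$ and $X=\gamma_s+V_\sigma$, so the three expressions in
\eqref{S} vanish.
\end{proof}

Let $\mathcal E$ be the space of smooth triples $(U,\eta,\mu)$ as above
that vanish for $s\notin J'$. Let $\mathcal F$ be the space of smooth maps
$\Omega\to\R^3$ that vanish for $s\notin J'$. Both are graded by the $C^k$
norms. The bundle $\gamma_\theta^\perp$ is trivial, so each of these spaces
is a finite product of spaces of smooth functions on a compact manifold
that vanish to infinite order at its boundary. Such spaces are tame in
the sense of Hamilton; see Section II.1.3 of \cite{Ha}.

By the last assertion of Lemma \ref{limit}, the formula
$$
\Psi(\e,\mathbf u)=\Phi\big(\e,(U^0,\eta^0,\mu^0)+\mathbf u\big)
$$
defines a map $\Psi\colon\R\times\mathcal E\to\mathcal F$, and
$\Psi(0,0)=0$. It is a smooth tame map since it is a nonlinear
differential operator; see Section II.2.2 of \cite{Ha}.

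\begin{lemma}\label{inverse}
On a neighborhood of $(0,0)$ the partial derivative
$\partial_{\mathbf u}\Psi(\e,\mathbf u)\colon\mathcal E\to\mathcal F$ has a
smooth tame family of right inverses.
\end{lemma}

\begin{proof}
Given a variation $(\dot U,\dot\eta,\dot\mu)$, put
$Z=\dot U+\e\dot\eta\,r^{-2}\gamma_\theta$. Then $\dot X=DZ$ and
$\dot Y=\e Z_\theta$. We introduce the functions
$$
u=\<Z,X\>,\qquad v=\dot\eta+\<Z,W_\theta\>,\qquad
y=\<Z,DX\>,\qquad z=\<Z,Y_\theta\>,
$$
and observe that $\<Z,Y\>=\e v$.

At $(\e,\mathbf u)=(0,0)$ the pointwise linear map
$(\dot U,\dot\eta)\mapsto(u,v,y,z)$ is an isomorphism. In fact, if the four
functions vanish, then $Z=\dot U$ is orthogonal to $X,Y,DX,Y_\theta$. Hence
$\dot U=0$ by Lemma \ref{limit}, and then $\dot\eta=0$. Since $\Omega$ is
compact, for $(\e,\mathbf u)$ near $(0,0)$ this map is still an isomorphism
and $X,Y,DX,Y_\theta$ is still a basis of $\R^4$. Thus we may prescribe
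$u,v,y,z$ freely, and we may define functions $a,b,c,d$ on $\Omega$ by
$$
2X_\theta=a\,DX+b\,Y_\theta+c\,X+d\,Y.
$$

We claim that
\begin{equation}\label{linear}
\begin{aligned}
\dot\Phi_1&=Du-y-\e^2r^{-2}\mu\dot\mu,\\
\dot\Phi_2&=u_\theta+Dv-ay-bz-cu-\e dv-\dot\mu,\\
\dot\Phi_3&=\e v_\theta-z.
\end{aligned}
\end{equation}
The first formula follows from $\<X,DZ\>=Du-y$. For the others we may
assume by continuity that $\e\neq0$. Then \eqref{identities} gives
$\dot\Phi_3=\<Y,Z_\theta\>=\e v_\theta-z$ and
$$
\dot\Phi_2+\dot\mu=\e^{-1}\<DZ,Y\>+\<X,Z_\theta\>
=Dv+u_\theta-2\<Z,X_\theta\>,
$$
which proves the claim.

To solve $\dot\Phi=(h_1,h_2,h_3)\in\mathcal F$ we set
\begin{equation}\label{choice}
v=au,\qquad y=Du-\e^2r^{-2}\mu\dot\mu-h_1,\qquad z=\e(au)_\theta-h_3.
\end{equation}
Then the first and third equations hold. In the second one the terms
containing $Du$ cancel, by the choice of $v$, and we are left with
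\begin{align*}
(1-\e ab)\,u_\theta&+(Da-c-\e ba_\theta-\e ad)\,u\\
&=h_2-ah_1-bh_3+(1-\e^2r^{-2}a\mu)\,\dot\mu.
\end{align*}
After shrinking the neighborhood, the coefficients of $u_\theta$ and
$\dot\mu$ are positive. Dividing by the first of them, we obtain an
ordinary differential equation
\begin{equation}\label{ode}
u_\theta+qu=h+w\dot\mu,\qquad w>0,
\end{equation}
on each circle where $(s,\sigma)$ is constant. On such a circle $\dot\mu$
is a constant at our disposal. With $Q=\int_0^\theta q\,d\theta$, we take
\begin{equation}\label{solution}
\dot\mu=-\frac{\int_0^{2\pi}e^Qh\,d\theta}{\int_0^{2\pi}e^Qw\,d\theta},
\qquad u=e^{-Q}\int_0^\theta e^Q(h+w\dot\mu)\,d\theta.
\end{equation}
Then $u$ solves \eqref{ode} and vanishes for $\theta=0$ and $\theta=2\pi$.
As the equation is periodic in $\theta$, so is $u$.

Formulas \eqref{choice} and \eqref{solution} determine
$(\dot U,\dot\eta,\dot\mu)$ linearly in terms of $(h_1,h_2,h_3)$. They
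involve no integration with respect to $s$. Hence the triple vanishes for
$s\notin J'$, that is, it belongs to $\mathcal E$. As a function of
$(\e,\mathbf u,h_1,h_2,h_3)$, it is a composition of nonlinear differential
operators and of integrations in $\theta\in[0,2\pi]$. The latter are linear
maps that are bounded in every $C^k$ norm. Therefore the composition is a
smooth tame map.
\end{proof}

The following form of the Nash--Moser theorem is Theorem III.1.1.3 in
\cite{Ha}.

\begin{lemma}\label{NM}
Let $\mathcal P$ be a smooth tame map from an open subset of a tame
Fr\'echet space into a tame Fr\'echet space. Assume that the derivative of
$\mathcal P$ is surjective at every point and has a smooth tame family of
right inverses. Then $\mathcal P$ is locally surjective, that is, the image
of any neighborhood of a point contains a neighborhood of the image of
that point.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{coil}]
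Let $\mathcal P(\e,\mathbf u)=(\e,\Psi(\e,\mathbf u))$, and let $\mathcal R$
be the right inverse given by Lemma \ref{inverse}. Then
$$
(\dot\e,h)\mapsto\big(\dot\e,\mathcal R(h-\dot\e\,\partial_\e\Psi)\big)
$$
is a smooth tame family of right inverses of the derivative of
$\mathcal P$ near $(0,0)$. By Lemma \ref{NM}, for every sufficiently small
$\e>0$ there is a solution $(U,\eta,\mu)$ of $\Phi=0$ that agrees with
\eqref{ends} for $s\notin J'$ and lies in a fixed $C^0$-bounded
neighborhood of $(U^0,\eta^0,\mu^0)$.

Define
$$
\tilde F(s,\theta)=\gamma(s,\theta)+\e\,W(s,s/\e,\theta).
$$
Then $\tilde F_s=X$ and $\tilde F_\theta=Y$, evaluated at $\sigma=s/\e$. By
$\Phi_1=0$ and \eqref{identities}, the metric induced by $\tilde F$ is
\begin{align*}
(1+\|\gamma_s\|^2+\e^2r^{-2}\mu^2)ds^2&+2\e\mu\,ds\,d\theta+r^2d\theta^2\\
&=(1+\|\gamma_s\|^2)ds^2+r^2(d\theta+\zeta'ds)^2,
\end{align*}
where $\zeta$ is defined by $\zeta'(s)=\e\,r(s)^{-2}\mu(s,s/\e)$ and
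$\zeta(s_0)=0$. Since $\|\gamma_s\|$ and $r$ do not depend on $\theta$, the
map $F(s,\theta)=\tilde F(s,\theta-\zeta(s))$ satisfies $(i)$. Part $(ii)$
follows from \eqref{ends} and the fact that $W$ is bounded independently
of $\e$.
\end{proof}

\begin{remark}{\em
Two points make the above work. The equations in \eqref{S} are regular at
$\e=0$, so no estimate uniform in $\e$ has to be proved by hand. In
addition, the function $\mu$ absorbs the obstruction to solving
\eqref{ode} on a circle, while it changes the metric only by a
diffeomorphism. This is what keeps the correction supported in $J'$.
}\end{remark}

\section{The immersions}

We now apply Proposition \ref{coil} on each interval of an admissible map
and join the resulting pieces.
\vspace{1ex}

Let $G$ be given by either part of Proposition \ref{slow} and let $s$ be
the parameter \eqref{s}. For $j\in\Z$, with the notation of
\eqref{admissible}, consider
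$$
\gamma^j(s,\theta)=\frac{\rho_p(t)}{k_p}\,\Gamma(\tau(t),\theta),
\qquad s=s(t),\quad t\in I_j.
$$
By Lemma \ref{curves} and \eqref{normal}, this map satisfies (a), (b) and
(c). Here $J=s(I_j)$, the interval $J'$ corresponds to the middle third of
$I_j$, and the frame is the one in Lemma \ref{curves}. Let $F^j$ be given
by Proposition \ref{coil} for a sufficiently small $\e_j>0$.

Let $f^j\colon I_j\times\R^m\to\Co^{m+1}$ be obtained from $G$ by replacing
the pair $(G_p,G_0)$ by $F^j(s(t),k_px_p)$. This adds
$ds^2=(1-\lambda^2)dt^2$ to \eqref{induced}, and hence $f^j$ induces $g$.
Moreover, $\|f^j\|\leq3\delta$. If $e_0=(1,0,\ldots,0)\in\Co^{m+1}$, then
\begin{equation}\label{thirds}
f^j(t,x)=\e_je^{is/\e_j}e_0+
\begin{cases}
G(t,x)&\text{on the first third of }I_j,\\
G(t,x-c_j)&\text{on the last third of }I_j,
\end{cases}
\end{equation}
where $c_j\in\R^m$ has $p$-th entry $\zeta(s_1)/k_p$ and all other entries
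zero. Define $b_j\in\R^m$, $j\in\Z$, by $b_0=0$ and $b_{j+1}=b_j+c_j$, and
set
\begin{equation}\label{f}
f(t,x)=f^j(t,x-b_j)\qquad\text{for }t\in I_j.
\end{equation}
Each piece of $f$ induces $g$. By \eqref{thirds}, the last $m$ components
of consecutive pieces fit together smoothly. The remaining component also
does so when $\e_j=\e_{j+1}$.

\begin{proof}[Proof of Theorem \ref{main}]
We take $G$ as in part $(ii)$ of Proposition \ref{slow}. Then $\lambda$ has
period $\log9$, so $L=s(t+\log9)-s(t)$ is constant and
$\gamma^{j+m}(s+L,\theta)=\gamma^j(s,\theta)$. Choose $\e>0$ such that
$L/\e\in2\pi\Z$, and small enough for Proposition \ref{coil} to apply to
$\gamma^0,\ldots,\gamma^{m-1}$. We can then take $\e_j=\e$ and
$$
F^{j+m}(s+L,\theta)=F^j(s,\theta)
$$
for all $j\in\Z$. Hence \eqref{f} is a smooth isometric immersion of
$\Hy^n$ into $\Co^{m+1}=\R^{2n}$. Since $\|f\|\leq3\delta$ and $\delta$ is
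arbitrarily small, part $(i)$ holds after a translation of $\R^{2n}$.

The frequencies of $I_{j+m}$ are nine times those of $I_j$. Therefore
$$
f^{j+m}(t+\log9,x/9)=f^j(t,x)\qquad\text{and}\qquad c_{j+m}=c_j/9,
$$
and the latter gives $b_{j+m}=b_m+b_j/9$. It follows that $f\circ\phi=f$
for
$$
\phi(t,x)=(t+\log9,\ b_m+x/9).
$$
In the upper half-space model $\phi$ is a homothety of ratio $1/9$ centered
at a boundary point, that is, a translation along a geodesic. This proves
$(iii)$.

On the slab $0\leq t\leq\log9$ all frequencies are $K$ or $9K$, where $K$
is as in the proof of Proposition \ref{slow}. Thus $f$ has period $2\pi/K$
in each $x_l$ there, and its second fundamental form is bounded on the
slab. The images of the slab under the powers of $\phi$ cover $\Hy^n$, and
$(ii)$ follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
Existence for $N\geq2n$ is given by Theorem \ref{main}, where for $(iii)$
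we use the quotient of $\Hy^n$ by the group generated by $\phi$. It remains
to exclude $N=2n-1$, and this is contained in known results.

By \cite{JK}, a complete $n$-manifold with scalar curvature bounded from
below that is isometrically immersed in a ball of radius $R$ of
$\R^{2n-1}$ has sectional curvatures with supremum at least $1/R^2$. This
rules out $(i)$. By \cite{Ca}, see also \cite{Mo}, an isometric immersion
of a hyperbolic $n$-manifold into $\R^{2n-1}$ has flat normal bundle. For
an isometric immersion with flat normal bundle of a complete hyperbolic
manifold into Euclidean space, the second fundamental form is unbounded
by \cite{DOV}, and the manifold is simply connected by \cite{Ni}. This
rules out $(ii)$ and $(iii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{warped}]
We take $G$ as in part $(i)$ of Proposition \ref{slow}. The frequencies
are integers, so the pieces \eqref{f} have period $2\pi$ in each $x_l$.
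Now the numbers $\e_j$ may have to be distinct, and the component of $f$
along $e_0$ must be adjusted.

Before choosing the $\e_j$, fix a compact interval $O_j$ of the variable
$s$ around the common endpoint of $s(I_j)$ and $s(I_{j+1})$, contained in
the interior of the union of the two adjacent outer thirds. By
\eqref{thirds}, on $O_j$ the component along $e_0$ depends only on $s$ and
contributes $ds^2$ to the metric. Hence we may replace it by any unit
speed curve $O_j\to\Co$ that agrees with $\e_je^{is/\e_j}$ near the left end
and with $\e_{j+1}e^{is/\e_{j+1}}$ near the right end.

If $\e_j$ and $\e_{j+1}$ are small compared with $\delta$ and with the
length of $O_j$, there is such a curve inside the disc of radius $\delta$.
Indeed, the two germs can be joined in that disc by a regular arc shorter
than $O_j$. By adding small oscillations away from its ends we make its
length equal to that of $O_j$, and then we parametrize it by arc length.

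Each $\e_j$ is subject to finitely many smallness conditions, so all of
them can be met. We obtain a smooth isometric immersion of
$I\times(\Sf^1)^m$ into $\R^{2n}$ with $\|f\|\leq3\delta$, and $\delta$ is
arbitrarily small.
\end{proof}

\end{document}
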